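\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\K}{\mathbf K}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\jac}{jac}
\DeclareMathOperator{\ord}{ord}

\title[$C^1$ and blow-analytic equivalence]{$C^1$ equivalence and
blow-analytic equivalence of real function germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kuo conjectured that the blow-analytic equivalence of real analytic
function germs is independent of $C^r$ equivalence for finite $r$. We
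prove that $C^1$ equivalent germs always have isomorphic resolutions of
singularities. They are blow-analytically equivalent in at most three
variables, and in any number of variables when the critical locus has
dimension at most one, whereas Kuo's conjecture holds from four
variables on. For Nash germs, the virtual Poincar\'e polynomial of the
link and the real motivic zeta functions are $C^1$ invariants.
\end{abstract}
\maketitle

\section*{Introduction}

Let $f:(\R^n,0)\to(\R,0)$ be an analytic function germ. Its link is the
intersection of $f^{-1}(0)$ with a small sphere centred at the origin.
When $f$ is a polynomial, G. Fichou and M. Shiota \cite{FS} proved that
the virtual Poincar\'e polynomial of the link does not depend on the
radius, and they asked how much more than the topology of the link is
invariant. The virtual Poincar\'e polynomial is not preserved by
homeomorphisms \cite{MCP}. Like the real motivic zeta functions
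\cite{Fi}, it is computed on a resolution of singularities. The
equivalence relation attached to resolutions is the blow-analytic
equivalence of T.-C. Kuo \cite{Kuo}, together with its Nash version
\cite{Fi2}.

How does this relation compare with differentiable changes of
coordinates? Two germs are $C^r$ equivalent if $f=g\circ h$ for a germ
$h$ of $C^r$ diffeomorphism. The family $x^4+tx^2y^2+y^4$ shows that
blow-analytic equivalence does not imply $C^1$ equivalence. Kuo
conjectured that, conversely, $C^r$ equivalence does not imply
blow-analytic equivalence for any finite $r$ (see the introduction of
\cite{KP2}). S. Koike and A. Parusi\'nski \cite{KP2} showed that in two
variables $C^1$ equivalence does imply blow-analytic equivalence,
although bi-Lipschitz equivalence does not. Their proof rests on a
classification by Newton--Puiseux roots \cite{KP1}, which is special to
the plane.

In this paper we answer the question in every dimension. Our main
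result, Theorem \ref{main}, says that $C^1$ equivalent analytic germs
have analytically isomorphic resolutions. It has two consequences.
\begin{itemize}
\item $C^1$ equivalent germs are blow-analytically equivalent if
$n\le3$, or if their critical locus has dimension at most one
(Corollary \ref{blow}). This covers all isolated singularities.
\item For arbitrary Nash germs, the virtual Poincar\'e polynomial of the
link and the zeta functions are $C^1$ invariants (Corollary \ref{link}).
\end{itemize}
Both bounds in the first statement are sharp. For every finite $r$ and
every $n\ge4$, we give $C^r$ equivalent polynomials that are not
blow-analytically equivalent; for $n=4$ their critical loci are surfaces
(Proposition \ref{example}).

A $C^1$ diffeomorphism lifts continuously to the blowing-up of the
origin, but in general not to further blowings-up. We therefore
construct a resolution that takes the Euclidean metric into account. At
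each stage, a coordinate neighbourhood is a family of thin curved boxes
of $\R^n$. The next centre is characterised by the size of $f$ on
smaller boxes, and a volume estimate shows that $h$ preserves it. On
the exceptional divisor, every limit of $h$ is a unitriangular map
matching the initial forms of $f$ and $g$. There is only one such map,
and it is analytic.

Our centres are modelled on the weighted centres of
Abramovich--Temkin--W\l odarczyk \cite{ATW} and McQuillan \cite{McQ},
and on their version for a foliation \cite{ABTW}. The presentation by
torus actions, and the use of the vertex to improve the invariant, are
due to W\l odarczyk \cite{W2}. Our condition on the metric is of
Hsiang--Pati type, see \cite{BBGM}. The use of maps infinitesimally
close to translations comes from the risometries of Halupczok \cite{Ha};
Bradley-Williams and Halupczok \cite{BH} proved that risometries of
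valued fields preserve motivic measures.

\vskip 5mm

The first section collects the known results that we use. In the second
we construct the resolution. In the third we state Theorem \ref{main},
derive its consequences, and then prove it.

\section{Preliminaries}

We write $u\lesssim v$ if $u$ is at most a constant multiple of $v$ near
the point under consideration, and $u\asymp v$ if $u\lesssim v\lesssim u$.
We denote by $|\cdot|$ the maximum norm and by $\|\cdot\|$ the Euclidean
norm.

\subsection{Blow-analytic equivalence}
A real modification is a proper surjective analytic map
$\sigma:(M,\sigma^{-1}(0))\to(\R^n,0)$, with $M$ a manifold, having a
complexification that is an open embedding outside a closed nowhere
dense set. Two germs $f$ and $g$ are \emph{blow-analytically equivalent}
\cite{Kuo} if there are real modifications $\sigma_f,\sigma_g$ and an
analytic isomorphism $\Phi:M_f\to M_g$ inducing a homeomorphism $H$ of
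$(\R^n,0)$ with $f=g\circ H$. Nash germs are \emph{blow-Nash equivalent}
\cite{Fi2} if moreover these maps are Nash, the modifications make the
functions and the Jacobian determinants normal crossings, and $\Phi$
preserves the multiplicities of the Jacobian determinants.

\begin{prop}[{\cite[Corollary 2.5]{KP1}}]\label{arcs}
A homeomorphism $H$ as above sends analytic arcs to analytic arcs.
\end{prop}

\subsection{Virtual Poincar\'e polynomial}
The virtual Poincar\'e polynomial $\beta\in\mathbf Z[u]$ is an additive
invariant of arc-symmetric sets. It is preserved by homeomorphisms with
arc-symmetric graph, and for a compact Nash manifold it is the
Poincar\'e polynomial with coefficients modulo $2$ \cite{MCP,Fi,MCP2}.

For a Nash germ $f$, let $A_l$ be the set of $l$-jets of arcs at the
origin along which $f$ has order $l$. The zeta function of $f$ is
$\sum_{l\ge1}\beta(A_l)u^{-ln}t^l$. The two zeta functions with signs are
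obtained by requiring the leading coefficient of $f$ along the arc to be
$1$ or $-1$.

\begin{prop}[\cite{Fi,Fi2}]\label{DL}
Let $\sigma:M\to\R^n$ be a Nash modification which is an isomorphism
over $\{f\ne0\}$, such that $f\circ\sigma$ and $\jac\sigma$ have
simultaneously only normal crossings. The three zeta functions are given
by Denef--Loeser formulae. These involve only the Nash isomorphism type
of $(M,\sigma^{-1}(0))$ equipped with the function $f\circ\sigma$ and
the divisor of $\jac\sigma$.
\end{prop}

\subsection{Resolution of singularities}\label{resol}

\begin{thm}[\cite{H,BM,W1}]\label{hiro}
Let $Q$ be a reduced complex space, considered near a compact set, and
let $I$ be a coherent ideal with nowhere dense zero set. There is a
projective bimeromorphic map $M\to Q$, with $M$ smooth, such that
$I\OO_M$ is a product of ideals of smooth hypersurfaces having only
normal crossings. The construction commutes with local isomorphisms and
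with complex conjugation. It is an isomorphism over the smooth points of
$Q$ where $I$ is trivial or is the ideal of a smooth hypersurface.
\end{thm}

We also use weighted blowings-up, in the form of \cite{W2}. Let a torus
$T=(\C^*)^k$ act properly on a complex manifold $B$, and let $C$ be a
closed invariant submanifold. Let $(I_l)_{l\in\mathbf Z}$ be invariant
ideals such that, locally, $C$ is defined by coordinates
$y_1,\dots,y_r$ with positive integer weights $v_1,\dots,v_r$, and $I_l$
consists of the functions of weighted order at least $l$. The analytic
spectrum of $\bigoplus I_l\tau^{-l}$ is the manifold obtained locally by
adding a variable $\tau$ and substituting $y_i=\tau^{v_i}y_i'$. Removing
the \emph{vertex} $\{y'=0\}$ gives the \emph{weighted blowing-up} $B'$.
Its open subset $\{\tau\ne0\}$ is $(B\setminus C)\times\C^*$. The torus
$T'=T\times\C^*$ acts properly on $B'$. The quotient $B'/T'$ is the
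projective spectrum over $B/T$ of the invariant part of
$\bigoplus_{l\ge0}I_l$, so it is projective and bimeromorphic over
$B/T$.

\subsection{Remez inequality}
Inequalities of the following kind are classical, see \cite{RY}. We need
a version that is uniform in the shape of the polydisc.

\begin{lem}\label{remez}
Let $\K=\R$ or $\C$, and let $c(y,s)$ be an analytic germ at the origin
of $\K^i\times\K^k$. There is $\eps>0$ such that, for all $\delta>0$ and
$d\ge0$, there is a constant $A$ with
$$R_i^d\,\sup_\Delta|\partial_i^dc(\cdot,s)|\le A\,\sup_S|c(\cdot,s)|.$$
Here $|s|\le\eps$, the set $\Delta\subset\K^i$ is any polydisc with
centre of norm at most $\eps$ and radii $R_1,\dots,R_i\le\eps$, and
$S\subset\Delta$ is any measurable set of relative volume at least
$\delta$.
\end{lem}

\begin{proof}
Consider $P=c(y_1+R_1\xi_1,\dots,y_i+R_i\xi_i,s)$ as a germ in
$(\xi,y,R,s)$. By Krull's theorem it lies in the ideal generated by its
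Taylor coefficients in $\xi$, and finitely many of them generate this
ideal. So there is $\rho>0$ such that, for small $(y,R,s)$, the function
$P$ is bounded on the complex polydisc $|\xi|\le2\rho$ by a constant
times the largest of these coefficients. After division by this
coefficient, the non-zero functions $P$ lie in a compact family of
non-zero holomorphic functions on $|\xi|<2\rho$. In such a family the
derivatives are bounded on $|\xi|\le\rho$, and the volume of
$\{\xi\in\K^i:|\xi|\le\rho,\ |P|\le t\}$ tends to $0$ uniformly with
$t$. It remains to replace $R$ with $R/\rho$.
\end{proof}

\section{A resolution adapted to the metric}

In this section $f$ is the complexification of a non-zero real analytic
germ vanishing at the origin.

\subsection{Models}
A \emph{model} of $f$ is a complex manifold $B$ with a proper action of
$T=(\C^*)^k$, an equivariant submersion $s:B\to\C^k$ with fibres of
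dimension $n$, and an invariant map $\mu$ from $B$ to a neighbourhood of
$0\in\C^n$. These data are holomorphic and compatible with a complex
conjugation. In this section ``fibre'' means fibre of $s$, and $\dd$ is
the differential along the fibres. We require the following.
\begin{enumerate}
\item[(M1)] The map $(\mu,s)$ is an open embedding of
$B^\circ=s^{-1}(T)$ in $\C^n\times T$, and $Q=B/T$ is projective and
bimeromorphic over the neighbourhood of $0$.
\item[(M2)] We have $f\circ\mu=s^aF$ with $F$ holomorphic and all
$a_j>0$. The components of $\mu$ generate the ideal of a monomial $s^b$.
\item[(M3)] Near each point there are monomials $m_1,\dots,m_n$ in $s$,
each dividing the next, and a basis $\omega_1,\dots,\omega_n$ of the
forms along the fibres, such that
$\sum\OO\,\dd\mu_i=\bigoplus\OO\,m_i\omega_i$.
\end{enumerate}
The $m_i$ are unique up to units, and we take them to involve only the
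$s_j$ vanishing at the point. We denote by $Z=\{s^b=0\}$ the reduced
divisor lying over the origin. It is compact modulo $T$, and we regard
$B$ as a germ along $Z$. Distances in the fibres of $B^\circ$ are
measured through $\mu$. The \emph{first model} is
$$B=(\C^n\setminus0)\times\C,\qquad\mu(y,s)=sy,\qquad a=\ord_0f,\qquad m_i=s.$$

Given linear coordinates on $\C^n$, a \emph{triangular chart} at
$p\in B$ is a system of coordinates $(\eta_1,\dots,\eta_n,s)$ with
$\eta(p)=0$ and
$$\mu_i=m_i\eta_i+\varphi_i(\eta_1,\dots,\eta_{i-1},s),\qquad
\dd\varphi_i\in\sum_{l<i}\OO\,m_l\,\dd\eta_l.$$
For two points of a fibre in such a chart, induction on $i$ gives
\begin{equation}\label{dist}
\max_{l\le i}|\mu_l(\eta,s)-\mu_l(\eta',s)|\asymp
\max_{l\le i}|m_l|\,|\eta_l-\eta_l'|.
\end{equation}
In particular $\varphi_i$ is a Lipschitz function of
$\mu_1,\dots,\mu_{i-1}$, uniformly in $s$.

\begin{lem}\label{triang}
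For generic linear coordinates on $\C^n$ there is a triangular chart at
$p$.
\end{lem}

\begin{proof}
Write the column $(\dd\mu_i)$ as $A\cdot(m_i\omega_i)$ with $A$
invertible. For generic coordinates, $A$ is the product of a lower
unitriangular matrix and an upper triangular one. Since $m_i$ divides
$m_l$ for $l>i$, the second factor can be absorbed in a change of the
basis $\omega$. Thus $\dd\mu_i-m_i\omega_i\in\sum_{l<i}\OO\,m_l\omega_l$.

Assume that $\eta_1,\dots,\eta_{i-1}$ are constructed, with
$\dd\eta_l\equiv\omega_l$ modulo $\omega_1,\dots,\omega_{l-1}$. Complete
them to coordinates on the fibres by functions $y$ vanishing at $p$, and
set $\varphi_i=\mu_i|_{y=0}$. The derivatives of $\mu_i$ in $y$ are
divisible by $m_i$. So $\eta_i=(\mu_i-\varphi_i)/m_i$ is holomorphic, and
$\dd\eta_i\equiv\omega_i$ modulo $\omega_1,\dots,\omega_{i-1}$. The forms
$\dd\mu_l$ with $l<i$ generate both $\sum_{l<i}\OO\,m_l\omega_l$ and
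$\sum_{l<i}\OO\,m_l\dd\eta_l$. Hence $m_l$ divides
$\partial\mu_i/\partial\eta_l$, and also $\partial\varphi_i/\partial\eta_l$.
\end{proof}

\subsection{Normal charts}
In a triangular chart, for $\gamma=(\gamma_{i+1},\dots,\gamma_n)$, let
$F_\gamma(\eta_1,\dots,\eta_i,s)$ be the coefficient of
$\eta_{i+1}^{\gamma_{i+1}}\cdots\eta_n^{\gamma_n}$ in $F$. For a full
multi-index $\alpha$, the coefficient $F_\alpha$ is a function of $s$.
A \emph{weight} is a vector $w\in\Q_{\ge0}^n$, and
$w\cdot\gamma=\sum_{l>i}w_l\gamma_l$. Weights are ordered
lexicographically, starting from the \emph{last} entry.

\begin{defn}
A triangular chart at a zero $p$ of $F$ is \emph{normal of weight} $w$ if
\begin{enumerate}
\item[(N1)] $F_\alpha(p)=0$ whenever $w\cdot\alpha<1$;
\item[(N2)] $m_l/m_i$ vanishes at $p$ whenever $i<l$ and $w_i>w_l$;
\item[(N3)] whenever $w_i>0$, there are $d\ge1$ and
$\gamma=(\gamma_{i+1},\dots,\gamma_n)$ with $dw_i+w\cdot\gamma=1$, such
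that $\partial_i^{d-1}F_\gamma$ is $\eta_i$ times a unit.
\end{enumerate}
\end{defn}

Once $w_{i+1},\dots,w_n$ are fixed, $w\cdot\gamma$ takes finitely many
values below $1$. By (N3), the weights of normal charts therefore
contain no infinite strictly increasing sequence.

\begin{lem}\label{normal}
Given finitely many zeros of $F$, there are real linear coordinates in
which each of them has a normal chart. The chart can be chosen real at a
real point.
\end{lem}

\begin{proof}
All choices below are generic, so it suffices to describe them at one
point $p$. Start with a triangular chart and argue by descending
induction on $i$. Assume that $w_{i+1},\dots,w_n$ are defined, that (N3)
holds for these indices, and that $F_\gamma(p)=0$ for all
$\gamma=(\gamma_{i+1},\dots,\gamma_n)$ with $w\cdot\gamma<1$. In the
fibre of $p$, let $\Lambda_i$ be the coordinate subspace of those
$\eta_l$, $l\le i$, for which $m_i/m_l$ is a unit. Set
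$$w_i=\max_{w\cdot\gamma<1}\frac{1-w\cdot\gamma}{\ord_p(F_\gamma|\Lambda_i)}.$$
If all these orders are infinite, then $w_i=0$ and we keep the chart.

Otherwise choose $\gamma$ realising the maximum, and let $d$ be the
corresponding order. Make a generic linear change of the first $i$
coordinates of $\C^n$, and apply Lemma \ref{triang} to
$(\mu_1,\dots,\mu_i)$, which depends only on $(\eta_1,\dots,\eta_i,s)$.
Keeping $\eta_{i+1},\dots,\eta_n$, we get a new triangular chart. In the
old chart write $(\dd\mu_l)_{l\le i}=A\cdot(m_l\dd\eta_l)_{l\le i}$. If
$v\in\C^i$ is the new $j$-th basis vector, the new field $\partial_j$ has
old components $(m_j/m_l)(A^{-1}v)_l$. It follows that $\Lambda_i$ is
unchanged, and that $\partial_i(p)$ is a generic tangent vector of
$\Lambda_i$. Hence $F_\gamma$ has order $d$ on the $\eta_i$-axis. The
equation $\partial_i^{d-1}F_\gamma=0$ defines a graph
$\eta_i=\psi(\eta_1,\dots,\eta_{i-1},s)$ through $p$, and we replace
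$\eta_i$ with $\eta_i-\psi$. The chart remains triangular, and (N3) holds
for $i$. It persists for larger indices, since only the first $i$
coordinates were changed, among themselves.

The definition of $w_i$ gives $F_{(c,\gamma)}(p)=0$ whenever
$cw_i+w\cdot\gamma<1$. So the induction continues, and it ends with (N1).
Finally, suppose that $m_{i+1}/m_i$ is a unit. Then
$\Lambda_i=\Lambda_{i+1}\cap\{\eta_{i+1}=0\}$, and the order of
$F_{(c,\gamma)}$ on $\Lambda_i$ is at least the order of $F_\gamma$ on
$\Lambda_{i+1}$ minus $c$. This gives $w_i\le w_{i+1}$, hence (N2).
\end{proof}

\subsection{Gauges}
A \emph{gauge of weight} $w$ at $p$ is a function
$$N=\max\Big(q(s),\ \max_{w_i>0}|\eta_i|^{1/w_i}\Big),$$
where $\eta$ is a triangular chart at $p$ and $q\ge0$ is continuous and
vanishes at $s(p)$, such that
\begin{equation}\label{gauge}
|F|\lesssim N,\qquad |m_l/m_i|\lesssim q^{\,w_i-w_l}\quad
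\text{for }i<l\text{ with }w_i>w_l.
\end{equation}

A normal chart defines a gauge, which we call \emph{normal}. Group the
indices $\alpha$ with $w\cdot\alpha<1$ according to their entries of
positive weight. There are finitely many groups. In each, choose finitely
many $F_\alpha$ generating the same ideal as the whole group. Let $q$ be
the maximum of the chosen $|F_\alpha|^{1/(1-w\cdot\alpha)}$ and of the
$|m_l/m_i|^{1/(w_i-w_l)}$ with $i<l$ and $w_i>w_l$. Expanding $F$ in the
variables of positive weight gives \eqref{gauge}.

The next lemma characterises normal gauges in metric terms.

\begin{lem}\label{compare}
Let $\tilde N$ be a normal gauge of weight $\tilde w$ at a point
$\tilde p$ of a model $\tilde B$ of some germ. There is a neighbourhood
$\tilde U$ of $\tilde p$ with the following property. Let $N$ be a gauge
of weight $w$ at $p\in B$, and let $U$ be a neighbourhood of $p$. Let
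$\theta:U\cap B^\circ\to\tilde U\cap\tilde B^\circ$ send fibres into
fibres and be uniformly bi-Lipschitz on them, with
$$|\tilde F\circ\theta|\lesssim|F|,\qquad|\tilde m_i\circ\theta|\asymp|m_i|.$$
Then $\tilde w\le w$. If $\tilde w=w$, then
$\tilde N\circ\theta\lesssim N$ near $p$. The same holds on real points if
the charts are real and $\theta$ is only a map between real points.
\end{lem}

\begin{proof}
We consider only the finitely many $\tilde F_\gamma$ for which $\gamma$
is a final segment of a multi-index used in (N3) or in $\tilde q$. Choose
$\eps$ as in Lemma \ref{remez} for all of them, and let $\tilde U$ be a
small polydisc of diameter less than $\eps$.

Fix $s\in T$ near $s(p)$, and $t\in(0,1]$ with $t\ge q(s)$. No constant
below depends on $s$ or $t$. In the fibre over $s$, let $\Pi$ be the
polydisc $|\eta_l|\le\min(\delta,t^{w_l})$, where $\delta$ is small and
fixed. By \eqref{gauge}, we have $|F|\lesssim t$ on $\Pi$, and the numbers
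$r_l=|m_l|t^{w_l}$ satisfy $r_n\lesssim\dots\lesssim r_1$. Assume that
$\tilde w<w$ does not hold. We prove by descending induction:

\smallskip
$(H_i)$ For $l>i$ we have $\tilde w_l=w_l$. On $\theta(\Pi)$ we have
$|\tilde\eta_l|\lesssim t^{w_l}$ for $l>i$, and
$|\tilde F_\gamma|\lesssim t^{1-w\cdot\gamma}$ for
$\gamma=(\gamma_{i+1},\dots,\gamma_n)$.
\smallskip

The case $i=n$ is the bound on $\tilde F\circ\theta$. Assume $(H_i)$. We
compute volumes in the coordinates $m_l\eta_l$ and
$\tilde m_l\tilde\eta_l$, in which $\theta$ is bi-Lipschitz by
\eqref{dist}. In the complex case the volumes below are to be squared.

Let $P\in\Pi$. The set of points of $\Pi$ within distance $r_i$ of $P$
has volume $\asymp r_i^{\,i}r_{i+1}\cdots r_n$, and so does its image.
By $(H_i)$ this image has width $\lesssim r_l$ in each direction $l>i$.
So its projection $S$ to the first $i$ coordinates has volume
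$\gtrsim r_i^{\,i}$. Let $y$ be the projection of $\theta(P)$. In the
coordinates $\tilde\eta_1,\dots,\tilde\eta_i$, let $\Delta$ be the
polydisc with centre $y$ and radii $\min(\eps,Ar_i/|m_l|)$. For every
large constant $A$, the set $S$ lies in $\Delta$ with relative volume
bounded below. The last radius is $\asymp t^{w_i}$, so Lemma \ref{remez}
gives
\begin{equation}\label{deriv}
|\partial_i^d\tilde F_\gamma|\lesssim t^{1-w\cdot\gamma-dw_i}
\quad\text{on }\Delta.
\end{equation}

Suppose $\tilde w_i>w_i$, and take $d,\gamma$ from (N3). The left side
of \eqref{deriv} is bounded below at $y$, and the right side is
$t^{d(\tilde w_i-w_i)}$. This is impossible, since $t$ can be arbitrarily
small when $s$ tends to $s(p)$. Hence $\tilde w_i=w_i$.

If $w_i>0$, then (N3) and \eqref{deriv} for the derivative of order $d-1$
give $|y_i|\lesssim t^{w_i}$. This bound is trivial if $w_i=0$. In both
cases, after increasing $A$, the polydisc $\Delta$ contains
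$(y_1,\dots,y_{i-1},0)$. Evaluating \eqref{deriv} at this point proves
$(H_{i-1})$.

Finally, $(H_0)$ and \eqref{gauge} give $\tilde N\lesssim t$ on
$\theta(\Pi)$. A point $P$ near $p$ belongs to $\Pi$ as soon as
$t\ge N(P)$, and the lemma follows.
\end{proof}

\begin{cor}\label{inv}
Let $N$ be a normal gauge at $p$.
\begin{enumerate}
\item Its weight $w(p)$ depends only on $p$, and $N$ is unique up to
$\asymp$. Both are compatible with $T$ and with conjugation.
\item At every zero $p_1$ of $F$ near $p$ we have $w(p_1)\ge w(p)$.
Equality holds if and only if $N(p_1)=0$, and then $N$ is $\asymp$ to the
normal gauge at $p_1$.
\item Either $q$ is zero, or it is $\asymp$ to a maximum of absolute
values of monomials in $s$ with non-negative rational exponents.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Lemma \ref{compare} to the identity in both directions.
The action of $T$ and the conjugation carry normal charts to normal
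charts, up to constant factors.

For (2), the lemma with $\tilde p=p$ and a normal gauge $N_1$ at $p_1$
gives $w(p)\le w(p_1)$. In case of equality it gives $N\lesssim N_1$, so
$N(p_1)=0$. Conversely, if $N(p_1)=0$, then $N$ is a gauge at $p_1$, after
translating the coordinates of weight zero. The lemma with $\tilde p=p_1$
gives $w(p_1)\le w(p)$ and $N_1\lesssim N$.

For (3), apply the lemma to the action of $\lambda\in T$ close to $1$, and
set $\eta=0$. We get $q(\lambda s)\lesssim q(s)$. Let $F_\alpha$ be one of
the coefficients defining $q$. The ideal generated by the germs
$F_\alpha(\lambda s)$ is stable under the derivations
$s_j\partial/\partial s_j$, so it is a monomial ideal. It is generated by
finitely many of these germs, so its elements are
$\lesssim q^{1-w\cdot\alpha}$. Thus we may replace $F_\alpha$ with the
monomial generators of this ideal.
\end{proof}

\subsection{The resolution process}\label{process}
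Assume that $F$ has a zero on $Z$. By Corollary \ref{inv} and compactness,
$w(p)$ attains a minimum $w$ among such zeros, and the set
$W=\{p:F(p)=0,\ w(p)=w\}$ is closed near $Z$. We use two kinds of
weighted blowings-up.

\vskip 3mm
\textit{Blowings-up of the first kind}.

The centre is $\{s_i=s_j=0\}$, with weights $1$. This is only a base
change of the submersion $s$. Normal charts and gauges pull back, and
weights are unchanged. Finitely many monomial ideals can be made locally
principal by such blowings-up \cite{Go}. By Corollary \ref{inv} and
compactness, we may therefore assume that near each point of $W\cap Z$
the function $q$ is zero or $\asymp$ to a single monomial.

\vskip 3mm
\textit{Blowings-up of the second kind}.

Say that a pair $(j,e)$ \emph{occurs} at $p\in W$ if $s_j(p)=0$ and $s_j$
has exponent $e>0$ in $q$. Finitely many pairs occur on $W\cap Z$. Choose
one, and let $C$ be the set of points where it occurs. By Corollary
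\ref{inv}, this is a closed invariant submanifold, given in a normal chart
by
$$s_j=0,\qquad\eta_i=0\quad(w_i>0).$$
Give $\eta_i$ the weight $Lw_i$ and $s_j$ the weight $L/e$, where $L$ is a
positive integer making these numbers integers. A function has weighted
order at least $l$ exactly when it is $\lesssim\max(N,|s_j|^e)^{l/L}$. So
the ideals $I_l$ do not depend on the chart, and they are invariant under
$T$ and conjugation. If no pair occurs, then $q=0$ along $W$; we take
$C=W$ and omit $s_j$ from all formulae. The blowing-up is given by
\begin{equation}\label{subst}
\eta_i=\tau^{Lw_i}\xi_i,\qquad s_j=\tau^{L/e}s_j',\qquad
F=\tau^LF',\qquad m_i'=\tau^{Lw_i}m_i.
\end{equation}
We put $s_l'=s_l$ for $l\ne j$, and the new submersion is $(s',\tau)$.

\begin{prop}\label{end}
Starting from the first model, this process reaches in finitely many
steps a model on which $F$ has no zero near $Z$. Its quotient $Q$ is
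isomorphic to $\C^n$ over every point $x\ne0$ where $f$ or its
differential is non-zero.
\end{prop}

\begin{proof}
Consider a blowing-up of the second kind, and $p\in C\cap Z$. We have
$\mu_i=m_i'\xi_i+\varphi_i$, and $m_l'$ divides
$\partial\varphi_i/\partial\xi_l$. For $i<l$, the exponent of $\tau$ in
$m_l'/m_i'$ is non-negative by \eqref{gauge}. So $(\xi,s',\tau)$ is a
triangular chart up to translation, and $B'$ is a model.

Put the vertex back for a moment. Let $v$ be its point over $p$ with
$\tau=0$. The function $q'=q/|\tau|^L$ is $\asymp$ to the same monomial as
$q$, written in $s'$, or it is zero. In particular it vanishes at $v$.
Moreover
$$F'_\alpha=\tau^{L(w\cdot\alpha-1)}F_\alpha,\qquad
m_l'/m_i'=\tau^{L(w_l-w_i)}m_l/m_i.$$
Hence $\xi$ is a normal chart of weight $w$ at $v$, with normal gauge
$N'=N/|\tau|^L$. The proof of Corollary \ref{inv}(2) is local and applies
at $v$. Near $v$ the weight is therefore at least $w$, with equality
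exactly on $\{N'=0\}$. The new factor $\C^*$ moves every point of $B'$ over
$p$ arbitrarily close to $v$. It preserves the weight and multiplies $N'$
by a constant. So the same conclusion holds at all points over $p$.

If $q=0$, the set $\{N'=0\}$ is the vertex, which is removed. Otherwise,
at a point of $B'$ over $p$ where $N'=0$, all $\xi_i$ of positive weight
vanish, so $s_j'\ne0$. Since $q'$ does not involve $\tau$, the pair
$(j,e)$ has disappeared and no new pair occurs. Nothing changes away from
$C$. After finitely many steps the minimal weight has therefore increased,
or $F$ has no zero on $Z$. Weights cannot increase indefinitely, so the
process stops.

Over $x\ne0$ the first model is locally $\C^n\times T$. If $f(x)\ne0$, no
centre has a point over $x$. If $x$ is a regular zero of $f$, the weight
is $(0,\dots,0,1)$ and $q=0$. The only centre over $x$ is then the smooth
hypersurface $\{F=0\}$, and its blowing-up does not change the quotient.
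\end{proof}

\section{$C^1$ invariance of the resolution}

A linear change of coordinates reduces any $C^1$ equivalence to the one
considered in the next statement.

\begin{thm}\label{main}
Let $f,g:(\R^n,0)\to(\R,0)$ be non-zero analytic germs with $f=g\circ h$,
where $h$ is a germ of $C^1$ diffeomorphism with $Dh(0)=\id$. There are
real modifications $\sigma_f,\sigma_g$, which are real parts of projective
bimeromorphic maps, and an analytic isomorphism
$$\Phi:(M_f,\sigma_f^{-1}(0))\to(M_g,\sigma_g^{-1}(0))$$
with the following properties.
\begin{enumerate}
\item The functions $f\circ\sigma_f$ and $\jac\sigma_f$ have
simultaneously only normal crossings, and the components of $\sigma_f$
generate a locally principal ideal. The map $\sigma_f$ is an isomorphism
over every point $x\ne0$ where $f$ or its differential is non-zero. The
same holds for $g$.
\item We have $f\circ\sigma_f=g\circ\sigma_g\circ\Phi$, and $\jac\sigma_f$
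and $(\jac\sigma_g)\circ\Phi$ differ by a unit.
\item The function $\|\sigma_g\circ\Phi\|^2/\|\sigma_f\|^2$ is analytic and
positive. It equals $1$ at the zeros of $f\circ\sigma_f$ outside
$\sigma_f^{-1}(0)$.
\end{enumerate}
If $f$ and $g$ are Nash, then $\sigma_f$, $\sigma_g$ and $\Phi$ can be
chosen Nash.
\end{thm}

We first give the applications, beginning with the link.

\begin{cor}\label{link}
Let $f$ and $g$ be $C^1$ equivalent Nash germs. Their links have the same
virtual Poincar\'e polynomial. Their zeta functions, with and without
signs, are equal.
\end{cor}

\begin{proof}
We may assume $f\ne0$. The equality of the zeta functions follows from
Theorem \ref{main} and Proposition \ref{DL}.

By (1), a linear change of coordinates multiplies $\|\sigma_g\|^2$ by a
positive unit. So in the original coordinates, for $t\in[0,1]$, the function
$$\rho_t=(1-t)\|\sigma_f\|^2+t\|\sigma_g\circ\Phi\|^2$$
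is locally a unit times a monomial in the equations of the components
$D_i$ of $D=\{f\circ\sigma_f=0\}$. For small $\eps$ and all $t$, the level
$\{\rho_t=\eps^2\}$ is therefore compact and transverse to each
$D_I=\bigcap_{i\in I}D_i$, including $D_\emptyset=M_f$. By Ehresmann's
theorem, the Betti numbers of the compact Nash manifolds
$D_I\cap\{\rho_t=\eps^2\}$ do not depend on $t$. Neither does
$$\beta(\{\rho_t=\eps^2\}\setminus D)=
\sum_I(-1)^{|I|}\beta(D_I\cap\{\rho_t=\eps^2\}).$$
For $t=0$ this is $\beta(S^{n-1})$ minus $\beta$ of the link of $f$. For
$t=1$ it is the same expression for $g$.
\end{proof}

\begin{cor}\label{blow}
Let $f$ and $g$ be $C^1$ equivalent analytic germs. Assume that $n\le3$,
or that the real critical locus of $f$ has dimension at most one. Then $f$
and $g$ are blow-analytically equivalent. If they are Nash, they are
blow-Nash equivalent.
\end{cor}

\begin{proof}
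We may assume that we are in the situation of Theorem \ref{main}. Let
$\Sigma_f\subset f^{-1}(0)$ be the set of real points over which the
complex map $\sigma_f$ is not an isomorphism, and define $\Sigma_g$
likewise. These analytic sets have codimension at least two. Away from the
origin they lie in the critical loci, which correspond under $h$. So under
either hypothesis they have dimension at most one, and they meet small
spheres in finite sets. By Zariski's main theorem
$\sigma_f^{-1}(\Sigma_f)=\{\jac\sigma_f=0\}$, and by (2) the map $\Phi$
sends this set onto $\sigma_g^{-1}(\Sigma_g)$.

The real fibres of $\sigma_f$ are connected. Indeed $\sigma_f$ is
dominated by a composition of blowings-up with smooth centres \cite{H}.
Such a composition has connected real fibres, and its real points map onto
$M_f$, by properness and density.

Let $x\in\Sigma_f\setminus0$. By (3), the map $\sigma_g\circ\Phi$ sends
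$\sigma_f^{-1}(x)$ into the finite set of points of $\Sigma_g$ of norm
$\|x\|$. So it is constant on this fibre. It is also constant on the other
fibres. By symmetry $\Phi$ maps the fibres of $\sigma_f$ onto those of
$\sigma_g$. Both maps are proper and surjective, so $\Phi$ induces a
homeomorphism $H$ with $f=g\circ H$.
\end{proof}

Neither bound in Corollary \ref{blow} can be raised. Examples of
isomorphic resolutions of germs that are not blow-analytically equivalent
were first given in \cite{FS2}. Here the germs are moreover $C^r$
equivalent.

\begin{prop}\label{example}
Let $r\ge1$ be an integer and $k=3r+5$. For $c=0,1$, set $f_c=PP_c$ with
\begin{align*}
P&=(z^2-xv^2)^2+(xv)^{2k}y^2,\\
P_c&=(z^2+xv^2)^2+(xv)^{2k}(y-cx^k)^2.
\end{align*}
For every $n\ge4$, the germs of $f_0$ and $f_1$ at the origin of $\R^n$ are
$C^r$ equivalent and not blow-analytically equivalent.
\end{prop}

\begin{proof}
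Let $h_0$ be the $C^{k-1}$ diffeomorphism which is the identity for
$x\ge0$ and replaces $y$ with $y+x^k$ for $x<0$. Then
$f_1\circ h_0=(1+R)f_0$, where $R=0$ on $\{xv=0\}$ and elsewhere
$$R=\begin{cases}(xv)^{2k}(x^{2k}+2yx^k)/P&\text{if }x<0,\\
(xv)^{2k}(x^{2k}-2yx^k)/P_0&\text{if }x>0.\end{cases}$$
In both cases the denominator is at least $x^2v^4\ge|xv|^4$ near the
origin. The derivatives of $R$ of order at most $r+1$ are therefore
$\lesssim|xv|^{2k-5r-9}$, and $R$ is $C^r$. The substitution
$(x,y,z,v)\mapsto(x,\lambda^{2-k}y,\lambda z,\lambda v)$ multiplies $f_0$ by
$\lambda^8$. With $\lambda=(1+R)^{1/8}$ it defines a $C^r$ map $h_1$ with
$Dh_1(0)=\id$, and $f_0\circ h_1=f_1\circ h_0$.

In $\R^4$, the zero set of $f_c$ is the union of the planes $\{z=v=0\}$ and
$\{x=z=0\}$ and of two Whitney umbrellas
$$\{z^2=xv^2,\ y=0\},\qquad\{z^2=-xv^2,\ y=cx^k\},$$
whose handles lie in the first plane. Let $\Gamma_c$ be the union of the
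$y$-axis, the $v$-axis, and the half-curves
$$\{x\ge0,\ y=z=v=0\},\qquad\{x\le0,\ y=cx^k,\ z=v=0\}.$$
The zero set is a manifold outside $\Gamma_c$, and at least four
half-sheets meet along $\Gamma_c\setminus0$. By local homology, a
homeomorphism $H$ with $f_1=f_0\circ H$ maps $\Gamma_1\times\R^{n-4}$ onto
$\Gamma_0\times\R^{n-4}$. The latter set is algebraic, since $\Gamma_0$ is
the union of three axes. If $H$ were blow-analytic, the image of the
$x$-axis would be an analytic arc, by Proposition \ref{arcs}. Its positive
half lies in $\Gamma_0\times\R^{n-4}$, so the whole arc would. But the
negative $x$-axis is not contained in $\Gamma_1$.
\end{proof}

\begin{rmk}
The modifications of Theorem \ref{main} are those of Kuo's definition. We
do not claim that they are compositions of blowings-up with smooth centres.
Note also that Corollary \ref{link} assumes an equivalence of functions. We
do not know whether a $C^1$ diffeomorphism matching only the zero sets
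preserves the virtual Poincar\'e polynomial of the link.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{main}]
We lift $h$ along the resolution process, and show that it induces an
analytic isomorphism over the origin. We then extend this isomorphism,
correct it, and pass to the quotient.

The germs $f$ and $g$ have the same order. Apply the process of
\S\ref{process} to the disjoint union of their first models. At each stage
we obtain models $B_f,B_g$ with the same torus and the same exponents
$a,b$. We write $f\circ\mu=s^aF$ and $g\circ\mu=s^aG$. Using (M1), put
$\theta(x,s)=(h(x),s)$ on real points, so that $G\circ\theta=F$.

\vskip 3mm
\textbf{Lifting of $h$}

We prove by induction that there is a holomorphic isomorphism
$\Theta:Z_f\to Z_g$ of germs along the real points, commuting with $s$ and
with conjugation, such that:
\begin{enumerate}
\item[(a)] near a real point $p\in Z_f$, the map $\theta$ sends the real
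points of $B_f^\circ$ into $B_g^\circ$ and has limit $\Theta(p)$ at $p$;
the same holds for $\theta^{-1}$ and $\Theta^{-1}$;
\item[(b)] the monomials $m_i$ are the same at $p$ and at $\Theta(p)$;
\item[(c)] $\Theta\circ\lambda=\lambda\circ\Theta$ near $p$ whenever
$\lambda\in T$ and both $p$ and $\lambda p$ are real.
\end{enumerate}
Note that $\lambda$ need not be real in (c). On the first model
$h(sy)/s\to y$, so $\Theta=\id$. A blowing-up of the first kind is a base
change, and we pull $\Theta$ back.

Consider a blowing-up of the second kind. By Lemma \ref{compare}, applied
to $\theta$ and to $\theta^{-1}$, the weights at a real zero $p\in Z_f$ of
$F$ and at $\Theta(p)$ agree, and the normal gauges satisfy
\begin{equation}\label{same}
N_g\circ\theta\asymp N_f.
\end{equation}
Taking minima on the fibres gives $q_g\asymp q_f$ for real $s$. So $\Theta$
maps $C_f\cap Z_f$ onto $C_g\cap Z_g$, first on real points and then on
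their complexifications. Outside $E=\{\tau=0\}$ we set
$\Theta'=\Theta\times\id$.

Now let $p\in C_f\cap Z_f$ be real. Choose real normal charts at $p$ and
$\Theta(p)$ for the same linear coordinates, as Lemma \ref{normal} allows,
and use the coordinates \eqref{subst} on both sides. Fix $s'$ such that
$(s',0)$ lies over a value $s$ near $s(p)$ with $s^b=0$. Let $\mathcal D$ be
the set of all $\xi$ whose coordinates of weight zero are small. We study
the maps $\Psi$ on $\mathcal D$, not assumed continuous, such that:
\begin{enumerate}
\item[(i)] $G'(\Psi(\xi),s',0)=F'(\xi,s',0)$;
\item[(ii)] $\Psi_i(\xi)-\xi_i$ depends only on $\xi_1,\dots,\xi_{i-1}$;
\item[(iii)] $\Psi$ lies over $\Theta:C_f\cap Z_f\to C_g\cap Z_g$, which
prescribes its coordinates of weight zero.
\end{enumerate}

\vskip 3mm
\textit{Limits of $\theta$}.

Let $(\xi^\nu,s'^\nu,\tau^\nu)\to(\xi^0,s',0)$ be a real sequence with
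$(s'^\nu,\tau^\nu)\in T'$. Write $\theta_\nu$ for the map induced by
$\theta$ over $(s'^\nu,\tau^\nu)$, in the coordinates $\xi$. By
\eqref{same}, these maps are uniformly bounded on bounded sets. Choose a
free ultrafilter, and for real $\xi$ let $\Psi(\xi)$ be the limit of
$\theta_\nu(\xi+\xi^\nu-\xi^0)$ along it. Then (i) holds because
$G'\circ\theta=F'$, and (iii) holds by (a).

For (ii), take two points of $\mathcal D$ that agree in the first $i-1$
coordinates and differ by $c$ in the $i$-th. At stage $\nu$, their images
in $\R^n$ agree in the first $i-1$ coordinates, differ by $m_i'c$ in the
$i$-th, and are at distance $O(m_i')$. These images tend to the origin,
where the Lipschitz constant of $h-\id$ tends to zero. After applying $h$,
the first $i-1$ coordinates differ by $o(m_i')$, and the $i$-th by
$m_i'c+o(m_i')$. In the chart of $B_g$, the function $\varphi_i$ is
uniformly Lipschitz in the first $i-1$ coordinates of $\R^n$. So the $i$-th
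coordinates of the two values of $\theta_\nu$ differ by $c+o(1)$. This
proves (ii).

\vskip 3mm
\textit{Uniqueness of the limit}.

We show that every map satisfying (i)--(iii), over $\R$ or over $\C$, is
given by
\begin{equation}\label{formula}
\Psi_i=\xi_i+\chi_i(\Psi_1,\dots,\Psi_{i-1},s'),
\end{equation}
with holomorphic functions $\chi_i$ that do not depend on $\Psi$.

Give degree $w_i$ to $\xi_i$, degree $1/e$ to $s_j'$, and degree zero to
the other $s_l'$. On $\tau=0$, the functions $F'$ and $G'$ are homogeneous
polynomials of degree $1$ in the variables of positive degree. Below,
$F'_\gamma$ is restricted to $\tau=0$. By descending induction on $i$, we
construct for $\gamma=(\gamma_{i+1},\dots,\gamma_n)$ functions
$P_\gamma(\xi_1,\dots,\xi_i,s')$ that are homogeneous of degree
$1-w\cdot\gamma$, do not depend on $\Psi$, and satisfy
$P_\gamma\circ\Psi=F'_\gamma$. We start with $P_\emptyset=G'|_{\tau=0}$. By
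(ii), the map $(\Psi_1,\dots,\Psi_i)$ is a translation on each line in the
direction $\xi_i$. Hence for all $d$,
\begin{equation}\label{transl}
(\partial_i^dP_\gamma)\circ\Psi=\partial_i^dF'_\gamma.
\end{equation}

Suppose $w_i=0$. The real limits above satisfy (ii) and (iii), so $\Theta$
is unitriangular in the coordinates of weight zero. Inverting this
holomorphic map gives \eqref{formula}, with $\chi_i$ of degree zero.

Suppose $w_i>0$, and take $d,\gamma$ from (N3) for $F$. The function
$\partial_i^{d-1}P_\gamma$ has degree $w_i$. So it equals $u\xi_i+v$, with
$u$ of degree zero and $v$ independent of $\xi_i$. Applying \eqref{transl}
to one real limit over $p$ shows that $u\ne0$ near $\Theta(p)$. Since
$\partial_i^{d-1}F'_\gamma$ vanishes on $\xi_i=0$, the map $\Psi$ sends this
hyperplane into $\{u\xi_i+v=0\}$. With (ii), this gives \eqref{formula}
for $\chi_i=-v/u$.

In both cases we continue the induction with
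$$P_{(c,\gamma)}=\frac1{c!}\,\partial_i^cP_\gamma\big|_{\xi_i=\chi_i}.$$

\vskip 3mm
\textit{End of the induction}.

Formula \eqref{formula} defines $\Theta'$ on $E\cap Z_f'$ over a
neighbourhood of $p$. It is homogeneous and unitriangular, so it preserves
the complement of the vertex. It depends neither on the sequence nor on the
ultrafilter, so $\theta$ converges to $\Theta'$ at every real point of
$Z_f'$. The same applies to $\theta^{-1}$. This proves (a), and shows that
$\Theta'$ is a homeomorphism on real points. Property (b) follows from
\eqref{subst}.

If $E$ is a component of $Z_f'$, then $\Theta'$ is holomorphic on it by
\eqref{formula}. On any other component, each coordinate of
$\Theta'=\Theta\times\id$ is a holomorphic function divided by a power of
$\tau$. It is locally bounded on real points, so it is holomorphic near
them. These maps agree on the intersections of the components, by
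continuity on real points. Since $Z_f'$ has normal crossings, $\Theta'$ is
holomorphic. So is its inverse, by symmetry.

Property (c) is inherited outside $E$, hence on all components other than
$E$. Suppose $E\subset Z_f'$, and consider two real points of $E$ related by
$\lambda\in T'$. Choose the same linear coordinates for their images in
$B_f$ and the corresponding points of $B_g$. The action of $\lambda$ carries
triangular charts to triangular charts, after multiplying the coordinates by
constants that are the same for $f$ and $g$. Two triangular charts with the
same linear coordinates and the same monomials differ by a change of the
form (ii), as the defining formula shows. So
$\lambda^{-1}\circ\Theta'\circ\lambda$ satisfies (ii). It satisfies (i) by
homogeneity, and (iii) by property (c) for $\Theta$. By uniqueness over $\C$
it equals $\Theta'$.

\vskip 3mm
\textbf{Extension of $\Theta$}

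We now work on the last models, where $F$ and $G$ are units. Let
$K_f\subset Q_f$ be the compact set of real points over the origin. An orbit
stable under conjugation is a torsor under a split torus, so it has a real
point by Hilbert's Theorem 90. Thus real points of $Q_f$ lift to real points
of $B_f$. By (c) and the slice theorem, $\Theta$ extends equivariantly to
the part of $Z_f$ over a neighbourhood of $K_f$.

Since $Q_f$ is projective over $\C^n$, the set $K_f$ has a basis of Stein
neighbourhoods. The homogeneous sections of a given degree of an equivariant
coherent sheaf on $B_f$ form a coherent sheaf on $Q_f$, and this operation
is exact. The same holds for $g$. By Cartan's Theorems A and B we find, over
neighbourhoods of $K_g$ and $K_f$:
\begin{itemize}
\item finitely many homogeneous functions $\psi_c$ on $B_g$, whose
differentials span the cotangent spaces of the fibres of $s$;
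\item homogeneous extensions $\phi_c$ of $\psi_c\circ\Theta$ to $B_f$, which
have the same spanning property because $Z_f$ is a union of fibres of $s$;
\item vector fields $V_c$ on $B_f$ tangent to these fibres, of degrees
opposite to those of $\phi_c$, with $\sum V_c\otimes\dd\phi_c=\id$ on the
fibres.
\end{itemize}
Averaging with conjugates makes these data real. For $x\in B_f$ and small
$t\in\C^k$, consider the equations in $y\in B_g$
\begin{equation}\label{system}
s_j(y)=(1+t_j)s_j(x),\qquad\sum_c\big(\psi_c(y)-\phi_c(x)\big)V_c(x)=0.
\end{equation}
For $x\in Z_f$ and $t=0$, the point $y=\Theta(x)$ is a solution. It is
non-degenerate, because the derivative of the second equation along the
fibre of $s$ is the inverse of that of $\Theta$. The implicit function
theorem gives a solution $y=\Phi_t(x)$. It is equivariant and real, by
uniqueness. It does not depend on $t_j$ when $s_j(x)=0$.

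\vskip 3mm
\textbf{Correction of the units}

Write $\rho$ for the sum of the squares of the components of $\mu$. Near
real points it is $s^{2b}$ times a unit. The functions
$$R_1(x,t)=\frac{g(\mu(\Phi_t(x)))}{f(\mu(x))},\qquad
R_2(x,t)=\frac{\rho(\Phi_t(x))}{\rho(x)}$$
are therefore invariant holomorphic units. They equal $1$ on $Z_f\times0$,
by (a), because $g\circ h=f$ and $\|h(x)\|/\|x\|\to1$. At a point of
$Z_f\times0$ where $s_j=0$, their derivatives in $t_j$ are $a_j$ and $2b_j$.

Choose a real invariant function $\kappa$ whose real zeros are those of
$\prod_{b_j=0}s_j$. A sum of squares of generators of the ideal of the image
of this divisor in $Q_f$ will do. We solve
\begin{equation}\label{units}
R_1(x,t)=1,\qquad R_2(x,t)-t_0\kappa(x)=1.
\end{equation}
Let $J(x)$ be the Jacobian matrix of the left sides in $(t_0,t)$ at $0$. It
has rank two at each real point $x\in Z_f$. Indeed $s_l(x)=0$ for some $l$
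with $b_l>0$, which gives the column $(a_l,2b_l)$. If $\kappa(x)\ne0$, an
independent column is $(0,-\kappa(x))$. Otherwise $s_j(x)=0$ for some $j$
with $b_j=0$, which gives the column $(a_j,0)$. Substitute
$(t_0,t)=J(x)^{\mathsf T}v$ with $v\in\C^2$. Then \eqref{units} has a unique
small solution $v(x)$, which is invariant, real, and zero on $Z_f$.

Set $\Phi(x)=\Phi_{t(x)}(x)$. This equivariant map extends $\Theta$ and
multiplies each $s_j$ by a unit. A vector in the kernel of its derivative at
a point of $Z_f$ is thus tangent to all the divisors $\{s_j=0\}$ through that
point. It is then killed by the derivative of $\Theta$, so it is zero. Hence
$\Phi$ is an isomorphism over neighbourhoods of $K_f$ and $K_g$.

\vskip 3mm
\textbf{Passage to the quotient}

The map $\Phi$ induces an isomorphism $(Q_f,K_f)\to(Q_g,K_g)$ that commutes
with conjugation and matches the pull-backs of $f$ and $g$. Apply Theorem
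\ref{hiro} to the ideals of these pull-backs, and let $M_f,M_g$ be the real
parts of the resulting manifolds. The isomorphism lifts to $\Phi:M_f\to M_g$.
Property (1) follows from (M2), Proposition \ref{end} and Theorem \ref{hiro};
the complex Jacobian determinant vanishes only where $f\circ\sigma_f$ does,
so it is locally a monomial times a unit. Equations \eqref{units} give (3)
and the first part of (2).

For the Jacobians, consider on each model the form of top degree
$$\mu^*(dx_1\wedge\dots\wedge dx_n)\wedge
\frac{ds_1}{s_1}\wedge\dots\wedge\frac{ds_k}{s_k}.$$
Its divisor is locally that of $m_1\cdots m_n/(s_1\cdots s_k)$. By (b), the
pull-back by $\Phi$ of the form on $B_g$ is an invariant unit times the form
on $B_f$. On $B_f^\circ$ this unit is the Jacobian determinant of
$\sigma_g\circ\Phi\circ\sigma_f^{-1}$. This completes the proof of (2).

\vskip 3mm
\textbf{The Nash case}

Assume that $f$ and $g$ are Nash, so that they are regular on \'etale
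neighbourhoods of the origin. We check by induction that the models are
algebraic. On an algebraic model the normal charts can be chosen Nash, since
they come from substitutions and the implicit function theorem. So the
centre $C$ and the ideals $I_l$ are locally defined by Nash functions.

Take a branch of $C$, and a countable field over which the model and the
Zariski closure of this branch are defined. An automorphism of $\C$ over this
field carries a Nash normal chart to a normal chart at the conjugate point,
with the same weight and the same exponents in $q$. The generic points of the
Zariski closure are dense in it, and they are conjugate to points of the
branch. So near $Z$ this closure is contained in $C$, and $C$ is algebraic.
For the same reason the ideals $I_l$ descend from the \'etale to the Zariski
topology at the generic points of $C$. They have no embedded component, so
they are algebraic. Hence the models, their quotients and the canonical
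resolutions are algebraic.

It remains to choose $\Phi$ Nash. We can take $\kappa$ regular. Each of
$\phi_c$, $\psi_c$, $V_c$ and $J$ is a finite combination of real regular
homogeneous sections, whose coefficients are analytic near $K_f$ or $K_g$.
These are compact sets of real points of affine varieties. So the
coefficients can be approximated by real polynomials, uniformly on complex
neighbourhoods. After this approximation, and after cancelling the monomials
$s^a$ and $s^{2b}$, equations \eqref{system} and \eqref{units} form an
algebraic system in $(x,y,v)$. Its non-degenerate solution persists, and gives
an equivariant real Nash isomorphism close to $\Phi$. It still multiplies each
$s_j$ by a unit and satisfies \eqref{units}, so the passage to the quotient
applies to it unchanged.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABTW} D. Abramovich, A. Belotto da Silva, M. Temkin,
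J. W\l odarczyk, \emph{Principalization on logarithmically foliated
orbifolds}, arXiv:2503.00926.

\bibitem{ATW} D. Abramovich, M. Temkin, J. W\l odarczyk, \emph{Functorial
embedded resolution via weighted blowings up}, Algebra Number Theory 18 (2024).

\bibitem{BBGM} A. Belotto da Silva, E. Bierstone, V. Grandjean, P. Milman,
\emph{Resolution of singularities of the cotangent sheaf of a singular
variety}, Adv. Math. 307 (2017).

\bibitem{BM} E. Bierstone, P. Milman, \emph{Canonical desingularization in
characteristic zero by blowing up the maximum strata of a local invariant},
Invent. Math. 128 (1997).

\bibitem{BH} D. Bradley-Williams, I. Halupczok, \emph{Riso-stratifications
and a tree invariant}, arXiv:2206.03438.

\bibitem{Fi} G. Fichou, \emph{Motivic invariants of arc-symmetric sets and
blow-Nash equivalence}, Compos. Math. 141 (2005).

\bibitem{Fi2} G. Fichou, \emph{Zeta functions and blow-Nash equivalence},
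Ann. Polon. Math. 87 (2005).

\bibitem{FS2} G. Fichou, M. Shiota, \emph{On almost blow-analytic
equivalence}, arXiv:0812.2335.

\bibitem{FS} G. Fichou, M. Shiota, \emph{Virtual Poincar\'e polynomial of the
link of a real algebraic variety}, arXiv preprint (2012).

\bibitem{Go} R. Goward, \emph{A simple algorithm for principalization of
monomial ideals}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem{Ha} I. Halupczok, \emph{Non-Archimedean Whitney stratifications},
Proc. London Math. Soc. 109 (2014).

\bibitem{H} H. Hironaka, \emph{Resolution of singularities of an algebraic
variety over a field of characteristic zero}, Ann. of Math. 79 (1964).

\bibitem{KP1} S. Koike, A. Parusi\'nski, \emph{Blow-analytic equivalence of
two variable real analytic function germs}, arXiv:0710.1046.

\bibitem{KP2} S. Koike, A. Parusi\'nski, \emph{Equivalence relations for two
variable real analytic function germs}, arXiv:0801.2650.

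\bibitem{Kuo} T.-C. Kuo, \emph{On classification of real singularities},
Invent. Math. 82 (1985).

\bibitem{MCP} C. McCrory, A. Parusi\'nski, \emph{Virtual Betti numbers of
real algebraic varieties}, C. R. Math. Acad. Sci. Paris 336 (2003).

\bibitem{MCP2} C. McCrory, A. Parusi\'nski, \emph{The weight filtration for
real algebraic varieties}, in Topology of stratified spaces, MSRI Publ. 58
(2011).

\bibitem{McQ} M. McQuillan, \emph{Very functorial, very fast, and very easy
resolution of singularities}, Geom. Funct. Anal. 30 (2020).

\bibitem{RY} N. Roytwarf, Y. Yomdin, \emph{Bernstein classes}, Ann. Inst.
Fourier 47 (1997).

\bibitem{W1} J. W\l odarczyk, \emph{Resolution of singularities of analytic
spaces}, Proceedings of G\"okova Geometry-Topology Conference 2008.

\bibitem{W2} J. W\l odarczyk, \emph{Functorial resolution by torus actions},
arXiv:2203.03090.

\end{thebibliography}

\end{document}
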